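\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\TV}[1]{\left\lVert #1\right\rVert_{\textup{TV}}}
\newcommand{\I}[1]{\llbracket #1\rrbracket}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\rt}{\mathsf c}
\newcommand{\dist}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\rs}{\rho_{\ast}}
\newcommand{\tmix}{t^N_{\textup{mix}}}
\allowdisplaybreaks

\begin{document}
\title[Approximating open lattice gases in equilibrium]{Approximating the stationary distribution of driven lattice gases with open boundaries}
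\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-dimensional lattice gases between two reservoirs. The bulk dynamics has finite range, preserves the Bernoulli measures and has a uniformly concave flux. It need not be attractive or exactly solvable. In the low density phase, we show that the stationary distribution, projected onto all but the last $b$ sites, is within total variation distance $Ce^{-cb}$ of a product measure, uniformly in the length of the segment. The entrance reservoir must preserve this product measure, while the exit may be any local mechanism that cannot sustain a sufficiently dense jam. The high density phase is symmetric. We also show that the mixing time is linear, with cutoff at an explicit time for a large class of exits.
\end{abstract}
\maketitle

\section{Introduction}

Driven lattice gases with reservoirs are basic models of nonequilibrium statistical mechanics. Particles enter a segment at one end, drift through it under a local interaction, and leave at the other end. Krug \cite{Kr} and Popkov and Sch\"utz \cite{PS} predicted a common phase diagram for such systems. In the low density phase, the entrance should determine the steady state, and the exit should be felt only in a boundary layer of bounded width.

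For the open asymmetric simple exclusion process (ASEP), this prediction holds in a strong form. Nestoridi and Schmid \cite{NS} proved, in large parts of the high and low density phases, that the stationary distribution is close in total variation to a product measure on macroscopic intervals. Sharp estimates were recently obtained by Schmid and Yang \cite{SY1,SY2,SY3}. These works use the exact solution of the open ASEP and its attractiveness, and a small change of the rates can destroy both. This leads to the following question: is the product approximation a feature of the solvable model, or of the phase? We show that it is a feature of the phase.

\subsection{Model and results}

Write $\I{a,b}=\Z\cap[a,b]$, and let $\nu_u$ be the Bernoulli product measure of density $u$ on any set of sites. Fix $R\geq2$ and rates $\rt(\xi,\xi')\geq0$ for distinct $\xi,\xi'\in\{0,1\}^R$ with the same number of particles. Let $L_z$ be the generator which replaces the pattern $\xi$ on $\I{z+1,z+R}$ by $\xi'$ at rate $\rt(\xi,\xi')$. The \textbf{reservoirs} $L_-$ and $L_+$ are two fixed Markov generators on $\{0,1\}^R$, acting on the first and the last $R$ sites. For $N\geq 2R$, the \textbf{open lattice gas} is the Markov chain $(\eta_t)_{t\geq0}$ on $\{0,1\}^N$ with generator
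\[
\cL_N=L_-+\sum_{z=0}^{N-R}L_z+L_+ .
\]
Its \textbf{flux} is the polynomial $j(u)=\nu_u\big[L_0\sum_{i=1}^R i\,\eta(i)\big]$. We make three assumptions.
\begin{itemize}
\item[(A1)] We have $\rt(\xi,\xi')>0$ whenever $\xi'$ arises from $\xi$ by moving one particle one step to the right. In every configuration, $L_-$ can fill a vacant site $1$, and $L_+$ can empty an occupied site $N$, without changing other sites.
\item[(A2)] Every $\nu_u$ is invariant for $\sum_{z\in\Z}L_z$.
\item[(A3)] We have $j''<0$ on $[0,1]$.
\end{itemize}
By (A1), the empty configuration can be reached from every state, so there is a unique stationary distribution $\mu$. We write $\mu_I$ for its projection onto $I$. Since $j(0)=j(1)=0$, the flux has a unique maximizer $\rs\in(0,1)$. For $\rho<\rs$, let $\bar\rho>\rs$ be the density with $j(\bar\rho)=j(\rho)$.

After enlarging $R$ and regrouping terms, this setup contains all finite range exclusion processes with positive drift and nearest neighbor jumps to the right. It also contains the Katz--Lebowitz--Spohn type gas \cite{KLS} in which a particle jumps from $x$ to a vacant site $x+1$ at rate $1+\delta(1-\eta(x-1)-\eta(x+2))$, where $|\delta|<\frac13$. To any example, one may add arbitrary local moves with symmetric rates, as this affects neither (A2) nor $j$. The resulting gases are in general not attractive.

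Removing one reservoir gives the \textbf{left half-line process} on $\{1,2,\dots\}$, with generator $\cL_\infty=L_-+\sum_{z\geq0}L_z$, and likewise the \textbf{right half-line process} on $\{\dots,-1,0\}$. A reservoir is \textbf{Bernoulli of density $\rho\in(0,1)$} if $\nu_\rho$ is invariant for its half-line process. The standard example is \textbf{Liggett's reservoir} \cite{L}, which applies the generators $L_z$ that cross the boundary, with the outside sites freshly sampled from $\nu_\rho$.

For a general $L_+$, call a probability measure $\gamma$ on $[0,1]$ a \textbf{far-field law} if $\int\nu_u\,\gamma(du)$ is a weak limit point of $Y^{-1}\sum_{y=1}^Y\pi^{(y)}$ as $Y\to\infty$. Here, $\pi$ is any stationary law of the right half-line process, and $\pi^{(y)}$ is $\pi$ seen from the site $-y$. The \textbf{effective density} of the exit is
\[
\rho_+:=\min\{a\geq\rs:\text{ every far-field law is supported in }[0,a]\}.
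\]
In words, it is the density of the densest jam which the exit can sustain. We say that the gas is in the \textbf{low density phase} if $L_-$ is Bernoulli of density $\rho<\rs$ and at least one of the following holds:
\begin{itemize}
\item[(LD1)] $\rho_+<\bar\rho$;
\item[(LD2)] $L_+$ is Bernoulli of density $r\in[\rho,\bar\rho)$.
\end{itemize}
The map $\eta(x)\mapsto1-\eta(N+1-x)$ preserves (A1)--(A3), exchanges the reservoirs and replaces $j(u)$ by $j(1-u)$. It defines the \textbf{high density phase}, to which all results transfer.

\subsubsection{The stationary distribution}

The following is our main result.

\begin{theorem}\label{thm:Main}
In the low density phase, there exist $C,c>0$ such that for all $N$ and $0\leq b<N$,
\begin{equation}\label{eq:Main}
\TV{\mu_{\I{1,N-b}}-\nu_\rho}\leq Ce^{-cb}.
\end{equation}
\end{theorem}

The assumption on the entrance is necessary, since \eqref{eq:Main} forces $\nu_\rho$ to be invariant for $\cL_\infty$. For two Bernoulli reservoirs, the theorem and its mirror image cover the entire shock region $\rho<r$, apart from the coexistence line $j(\rho)=j(r)$. Thus they locate the first order transition for every gas satisfying (A1)--(A3). Near the product line $\rho=r$, concavity is not needed.

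\begin{theorem}\label{thm:Small}
Assume only \textup{(A1)} and \textup{(A2)}, and let $L_-$ be Bernoulli of density $\rho$ with $j'(\rho)>0$. There exist $\eps_0,C,c>0$ with the following property. If the rates of $L_+$ differ by at most $\eps_0$ from those of Liggett's reservoir of density $\rho$, then \eqref{eq:Main} holds, and all nonzero eigenvalues of $\cL_N$ have real part at most $-c$.
\end{theorem}

\subsubsection{Mixing times}

Let $\tmix(\eps)$ be the first time at which the law of $\eta_t$ is within total variation distance $\eps$ of $\mu$ for every initial configuration.

\begin{theorem}\label{thm:Mixing}
In the low density phase, $\tmix(\eps)$ is of order $N$ for every $\eps\in(0,1)$. Suppose in addition that $L_+$ is Bernoulli of density $a\in[\rs,\bar\rho)$, or that $\rho_+=\rs$, in which case we set $a=\rs$. Then for every $\eps\in(0,1)$,
\begin{equation}\label{eq:Cutoff}
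\lim_{N\to\infty}\frac{\tmix(\eps)}{N}=\frac{\bar\rho-\rho}{j(a)-j(\rho)} .
\end{equation}
\end{theorem}

\begin{remark}
Consider the open ASEP of \cite{NS} with parameters $q<1$ and $\alpha<\min(\beta,\frac{1-q}2)$, so that $\rho=\alpha/(1-q)$. If $\beta\leq\frac{1-q}{2}$, the exit is Bernoulli of density $1-\beta/(1-q)$. For larger $\beta$, the maximal stationary law on the half-line has current $\frac{1-q}4$, see \cite{L,Sa}, and attractiveness gives $\rho_+=\frac12$. Hence \eqref{eq:Main} and \eqref{eq:Cutoff} cover its whole low density phase.
\end{remark}

We do not treat the maximal current phase or the coexistence line. We also do not know whether \textup{(LD1)} is necessary for \eqref{eq:Main} when the exit is arbitrary.

\subsection{Related work}

Liggett \cite{L} proved local convergence of the stationary open ASEP to product measures, and Derrida et al.\ \cite{DEHP} found its matrix product form. Total variation estimates on growing intervals begin with \cite{NS}. They were extended by Yang \cite{Y} and sharpened in \cite{SY1,SY2,SY3}; for the ASEP in the fan region, \eqref{eq:Main} is Theorem~1.6 of \cite{SY3}. For attractive systems with product invariant measures, Bahadoran \cite{B} established the phase diagram at the level of the density profile. Gantert et al.\ \cite{GNS} showed that the open ASEP mixes in linear time in the high and low density phases, and conjectured cutoff. Elboim and Schmid \cite{ES} proved \eqref{eq:Cutoff} for the open TASEP.

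Without attractiveness, shocks are the main obstacle. The relative entropy method of Yau \cite{Yau} requires smooth solutions, and the theorem of Rezakhanlou \cite{R} requires a monotone coupling. The compensated compactness method of Fritz \cite{F}, see also \cite{FT}, goes beyond shocks when a symmetric dynamics of diverging strength is added. Our rates are fixed. Moreover, Theorem~\ref{thm:Main} asks for more than a hydrodynamic limit, which does not detect a relative entropy of size $o(N)$.

\subsection{Main ideas and concepts}

The proof has a microscopic and a macroscopic part. In the microscopic part, we show that an observable evolving under the semigroup loses its dependence on sites to the right of the backward characteristic. This is an $L^2(\nu_\rho)$ estimate with exponential weights, in the spirit of Davies \cite{D}. It says that an interval on which the law is close to $\nu_\rho$ grows at speed $j'(\rho)$, unless the process visits a set of exponentially small $\nu_\rho$-measure. Thus a relative entropy of size $o(N)$ is enough to obtain a total variation bound.

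In the macroscopic part, we supply this entropy bound. We reveal the configuration from left to right, and weight the entropy of each site by a function of the height. The predicted density of the next site is almost a martingale, which yields local equilibrium, as for the conditionally identically distributed sequences of \cite{BPR}. The weighted inequality then shows that the limiting height is a viscosity solution. The principle that one entropy suffices for a concave flux is due to Panov \cite{P} and De Lellis et al.\ \cite{DOW}, who also pass through viscosity solutions. The link between microscopic and macroscopic entropy goes back to Kosygina \cite{Ko} and to Jensen and Varadhan \cite{Var}.

Entropy alone does not determine the phase, since it allows a jam at the entrance to carry a current larger than $j(\rho)$. We exclude this by showing that a finite fluctuation would detach such a jam forever. Finally, we iterate both parts over dyadic distances from the exit.

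\subsection{Outline of the paper}

Section~\ref{sec:Prelim} contains preliminaries. In Section~\ref{sec:Info}, we study the propagation of information and prove Theorem~\ref{thm:Small}. The weighted entropy inequality is established in Section~\ref{sec:Entropy}, and the macroscopic dynamics in Section~\ref{sec:Macro}. In Section~\ref{sec:Proofs}, we prove Theorems~\ref{thm:Main} and~\ref{thm:Mixing}. Section~\ref{sec:Info} is independent of Sections~\ref{sec:Entropy} and~\ref{sec:Macro}.

\section{Preliminaries on driven lattice gases}\label{sec:Prelim}

Throughout, we fix $\rho\in(0,1)$ and set $\nu=\nu_\rho$, $\chi=\rho(1-\rho)$ and $e_x=\eta(x)-\rho$. Constants $C,c>0$ may change from line to line and never depend on $N$. A sequence indexed by $n$ is \textbf{exponentially small} if it is at most $e^{-cn}$ for some $c>0$ and all large $n$.

\subsection{Graphical construction and height function}

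We give each of the generators $L_z$ and $L_\pm$ a Poisson clock with independent marks, and couple different processes through their common clocks. Counting chains of clock rings gives a constant $C_0\geq1$ with the following \textbf{finite speed} property. Suppose that two processes differ initially only on $(x,\infty)$, and share all generators which involve no site of $(x,\infty)$. Then, with probability at least $1-Ce^{-t}$, they agree on $(-\infty,x-C_0t]$ until time $t$. The same holds with left and right exchanged.

Let $-h_t(0)$ be the net number of particles inserted by $L_-$ until time $t$, and define the \textbf{height function} by $h_t(x)=h_t(0)+\sum_{y\leq x}\eta_t(y)$. A move of $L_z$ changes only the heights in $\I{z+1,z+R-1}$, and a move of $L_-$ only those in $\I{0,R-1}$. For $R\leq x\leq N-R$, the \textbf{current} $J_x=-\cL_Nh(x)$ is a translate of a local function with $\nu_u[J_x]=j(u)$. If $g$ is $h(x)$ or a fixed local function, its Dynkin martingale has bounded jumps occurring at a bounded rate. Hence, for all $\eps,T>0$,
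\begin{equation}\label{eq:Martingale}
\P\Big(\sup_{t\leq Tn}\Big|g_t-g_0-\int_0^t(\cL_Ng)_s\,ds\Big|>\eps n\Big)\leq Ce^{-cn},
\end{equation}
uniformly in the position of $g$ and in the initial law.

\subsection{Entropy and entropy flux}

For $r\in(0,1)$, set
\[
S_r(u)=u\log\frac ur+(1-u)\log\frac{1-u}{1-r},\qquad F_r(u)=\int_r^uS_r'(w)j'(w)\,dw .
\]
Any two pairs $(S_r,F_r)$ differ by a linear combination of $(1,0)$, $(0,1)$ and $(u,j(u))$. Let $V(\xi)=\sum_{\xi'}(\rt(\xi',\xi)-\rt(\xi,\xi'))$, and let $V_z$ be $V$ evaluated on $\I{z+1,z+R}$. Then $\nu_u[L_zf]=\nu_u[V_zf]$ for all $u$ and all local $f$. Similarly, define $V_\pm$ by $\nu[L_\pm f]=\nu[V_\pm f]$.

\begin{lemma}\label{lem:Algebra}
There is a function $G_0$ of $\eta(1),\dots,\eta(R-1)$ whose translates satisfy $V_z=G_z-G_{z+1}$, and
\begin{equation}\label{eq:Identities}
F_\rho(u)=S_\rho'(u)j(u)+\nu_u[G_0],\qquad \nu\Big[L_0\sum_{i,k=1}^R\min(i,k)e_ie_k\Big]=\chi j'(\rho).
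\end{equation}
If $L_-$ is Bernoulli of density $\rho$, then $V_-=-G_0$.
\end{lemma}

\begin{proof}
Expand $V_0=\sum_Av_A\prod_{x\in A}e_x$, and note that $v_\emptyset=0$. Applying (A2) to $\prod_{x\in A}e_x$ shows that the coefficients sum to zero over the translates of each $A$. This gives $G_0$, which we normalize by $\nu[G_0]=0$. Next,
\[
j(u)=\sum_i i\,\textup{Cov}_{\nu_u}(G_0-G_1,\eta(i))=-\sum_i\textup{Cov}_{\nu_u}(G_0,\eta(i))=-u(1-u)\frac{d}{du}\nu_u[G_0].
\]
As $S_\rho''(u)=1/(u(1-u))$, the two sides of the first identity have the same derivative, and both vanish at $\rho$.

For the second identity, write $2\min(i,k)=(i+k)-|i-k|$. Since $L_0$ conserves $\sum_ke_k$, the first part contributes $\nu[(\sum_ke_k)L_0\sum_iie_i]=\chi j'(\rho)$. The second part is a multiple of $\sum_{i<k}(k-i)v_{\{i,k\}}=0$. Finally, $\nu[\cL_\infty f]=\nu[(V_-+G_0)f]$ for local $f$, which gives the last claim.
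\end{proof}

\section{Propagation of information along characteristics}\label{sec:Info}

In this section, we assume only (A1), (A2), and that $L_-$ is Bernoulli of density $\rho$ with $j'(\rho)>0$. Write $P_t=e^{t\cL_N}$. For a law $\pi$ on $\{0,1\}^N$ and real $x\leq N$, set
\[
\dist(\pi,x)=\TV{\pi_{\I{1,x}}-\nu},
\]
which is zero for $x<1$.

\begin{proposition}\label{pro:Step}
Let $0<v<j'(\rho)$. There exist $C,c>0$ such that the following holds for all $x\geq1$ and $t\geq0$ with $y:=\lceil x+C_0t\rceil\leq N-R$. For every law $\pi$, there is an event $A$, depending only on the sites $\I{1,y}$, with $\nu(A)\leq e^{-ct}$ and
\[
\dist(\pi P_t,x)\leq\dist(\pi,x-vt)+\pi(A)+Ce^{-ct}.
\]
\end{proposition}

\subsection{An estimate with exponential weights}

Let $\Pi_x$ be the conditional expectation under $\nu$ given the sites $\I{1,x}$, and let $\|\cdot\|$ be the norm of $L^2(\nu)$. For a local function $f$ on the left half-line and $\kappa\in(0,1]$, set
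\[
f_x=\Pi_xf-\Pi_{x-1}f,\qquad Wf=\sum_{x\geq1}e^{\kappa x}f_x,\qquad \|f\|_\kappa^2=\sum_{x\geq1}e^{\kappa x}\|f_x\|^2 .
\]

\begin{lemma}\label{lem:Weighted}
For all local $f$ and $\kappa\in(0,1]$, we have $2\nu[Wf\cdot\cL_\infty f]\leq(-\kappa j'(\rho)+C\kappa^{4/3})\|f\|_\kappa^2$.
\end{lemma}

\begin{proof}
Let $Z=\sum_{x,x'\geq1}e^{\kappa\min(x,x')}f_xf_{x'}$ and $\Delta_z=f_{z+1}+\dots+f_{z+R}$. We claim that
\begin{equation}\label{eq:Gamma}
\nu[2Wf\cdot L_zf-L_zZ]\leq\Gamma_z:=e^{\kappa z}\,\nu\Big[2\sum_{i=1}^Re^{\kappa i}f_{z+i}\,L_z\Delta_z-L_z\sum_{i,k=1}^Re^{\kappa\min(i,k)}f_{z+i}f_{z+k}\Big].
\end{equation}
To see this, expand the left-hand side in pairs $x\leq x'$. Note that $L_z$ treats $f_x$ as a constant for $x\leq z$, and that it commutes with $\Pi_x$ for $x\geq z+R$. Pairs with $x\leq z$ therefore cancel. Pairs with $x<x'$ and $x'>z+R$ vanish by orthogonality. Pairs with $x=x'>z+R$ give a positive multiple of $\nu[2f_xL_zf_x-L_zf_x^2]\leq0$. The remaining pairs give $\Gamma_z$.

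The same bound holds for $L_-$, with a term $\Gamma_-$ defined like $\Gamma_0$. Since $\nu[\cL_\infty Z]=0$, it suffices to estimate $\Gamma_-+\sum_{z\geq0}\Gamma_z$. Expanding in $\kappa$ yields
\begin{equation}\label{eq:GammaExp}
\Gamma_z\leq e^{\kappa z}\big(-D_z+\kappa K_z+C\kappa^2\|\Delta_z\|^2\big),\qquad\Gamma_-\leq C\kappa\|\Delta_0\|^2,
\end{equation}
where $D_z=\nu[L_z\Delta_z^2-2\Delta_zL_z\Delta_z]\geq0$ and
\[
K_z=\nu\Big[2\sum_ii f_{z+i}\,L_z\Delta_z-L_z\sum_{i,k}\min(i,k)f_{z+i}f_{z+k}\Big].
\]

Write $f_{z+1}=e_{z+1}\beta_z$, where $\beta_z$ depends only on $\I{1,z}$, and let $\delta_z=\Pi_z\beta_{z+1}-\beta_z$. Moving a particle from $z+1$ to $z+2$ changes $\Pi_{z+2}\Delta_z$ by exactly $\delta_z$. Hence (A1) and Jensen's inequality give $\|\delta_z\|^2\leq CD_z$. Moreover,
\[
\|\beta_{z+1}-\beta_z\|^2=\|\beta_{z+1}\|^2-\|\beta_z\|^2-2\nu[\beta_z\delta_z].
\]
We multiply by $e^{\kappa z}$ and sum, using that the weights increase and that $\beta_z=0$ for large $z$. With $D=\sum_ze^{\kappa z}D_z$, this gives
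\begin{equation}\label{eq:U}
U:=\|\beta_0\|^2+\sum_{z\geq0}e^{\kappa z}\|\beta_{z+1}-\beta_z\|^2\leq C\|f\|_\kappa\sqrt D .
\end{equation}
Now $K_z$ is a bounded quadratic form in $(f_{z+1},\dots,f_{z+R})$. If each $f_{z+i}$ is replaced by $e_{z+i}\beta_z$, it equals $-\chi j'(\rho)\|\beta_z\|^2=-j'(\rho)\|f_{z+1}\|^2$ by \eqref{eq:Identities}. By Cauchy--Schwarz,
\[
\sum_ze^{\kappa z}K_z\leq-e^{-\kappa}j'(\rho)\|f\|^2_\kappa+C\|f\|_\kappa\sqrt U .
\]
Also $\|\Delta_0\|^2\leq CU\leq C\|f\|_\kappa\sqrt U$. Inserting these bounds and \eqref{eq:U} into \eqref{eq:GammaExp}, we obtain
\[
2\nu[Wf\cdot\cL_\infty f]\leq-D+C\kappa\|f\|_\kappa^{3/2}D^{1/4}+(-\kappa j'(\rho)+C\kappa^2)\|f\|_\kappa^2 .
\]
Young's inequality finishes the proof.
\end{proof}

\subsection{From exponential weights to total variation estimates}

On functions of $\I{1,y}$, the operator $\Pi_y\cL_\infty$ generates the gas with Liggett's reservoir of density $\rho$ at the right end. It preserves $\nu$, and it satisfies the bound of Lemma~\ref{lem:Weighted}, because $Wf$ is again a function of $\I{1,y}$.

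\begin{proof}[Proof of Proposition~\ref{pro:Step}]
Fix $v'\in(v,j'(\rho))$, and choose $\kappa$ such that the factor in Lemma~\ref{lem:Weighted} is at most $-\kappa v'$. Let $g$ be an indicator function on $\I{1,x}$ with $\dist(\pi P_t,x)=\pi[P_tg]-\nu[g]$. Set $f=e^{t\Pi_y\cL_\infty}g$ and $\tilde f=\Pi_{x-vt}f$. Finite speed gives $|P_tg-f|\leq Ce^{-t}$, while Lemma~\ref{lem:Weighted} gives
\[
\|f-\tilde f\|^2\leq e^{-\kappa(x-vt)}\|f\|_\kappa^2\leq e^{-\kappa(x-vt)}e^{-\kappa v't}\|g\|^2_\kappa\leq e^{-\kappa(v'-v)t}.
\]
With $c=\kappa(v'-v)/3$, the event $A=\{|f-\tilde f|>e^{-ct}\}$ thus satisfies $\nu(A)\leq e^{-ct}$. The function $\tilde f$ takes values in $[0,1]$, depends only on $\I{1,x-vt}$, and has mean $\nu[g]$. Hence $\pi[\tilde f]-\nu[g]\leq\dist(\pi,x-vt)$, and we conclude.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Small}]
Fix $\kappa$ as above and write $\cL_N=\Pi_N\cL_\infty+B$. The operator $B$ annihilates functions of $\I{1,N-R}$, so
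\[
\|Bf\|\leq C\eps_0\|f-\Pi_{N-R}f\|\leq C\eps_0e^{-\kappa N/2}\|f\|_\kappa,\qquad \|Bf\|_\kappa\leq C\eps_0\|f\|_\kappa .
\]
For small $\eps_0$, Lemma~\ref{lem:Weighted} yields $\|P_tg\|_\kappa\leq e^{-ct}\|g\|_\kappa$. As $\|\cdot\|_\kappa$ is a norm modulo constants, this proves the claim on the eigenvalues. If $g$ is an indicator function on $\I{1,N-b}$, then
\[
|\mu[g]-\nu[g]|\leq\int_0^\infty|\nu[BP_tg]|\,dt\leq Ce^{-\kappa N/2}\|g\|_\kappa\leq Ce^{-\kappa b/2}.\qedhere
\]
\end{proof}

\section{A weighted entropy inequality}\label{sec:Entropy}

In this section, the reservoirs are arbitrary. Since we need exponential error bounds, we study the process conditioned on events which are not exponentially small. A \textbf{conditioned sequence} consists of scales $n\to\infty$, lengths $N=N_n\geq n$, laws $\P$ of the process on $[0,Tn]$ whose initial law is at most $e^{Cn}\nu$, and laws $\Q=\P(\,\cdot\,|\,E_n)$ with $\P(E_n)\geq e^{-o(n)}$. Events of exponentially small $\P$-probability, such as those in \eqref{eq:Martingale}, have vanishing $\Q$-probability.

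\subsection{Revealing the configuration from the left}

We consider the finite Markov chain $\omega=(h(0)\bmod n^2,\eta)$. Let $\tilde\nu$ be the product of the uniform measure and $\nu$, and let $\Q_t$ be the law of $\omega_t$ under $\Q$, which is Lipschitz in $t$. We may assume that $\Q_t$ is strictly positive. Indeed, we can mix both $\P$ and $\Q$, with weight $N^{-2}$, with the process started from $\tilde\nu$. This preserves $\Q\leq e^{o(n)}\P$ and changes probabilities and entropies by $o(1)$.

Let $\cF_x$ be generated by $h(0)\bmod n^2$ and $\eta(1),\dots,\eta(x)$. Under $\Q_t$, let $p_z$ be the conditional law of $(\eta(z+1),\dots,\eta(z+R))$ given $\cF_z$. We call $\hat u_z=\Q_t(\eta(z+1)=1\,|\,\cF_z)$ the \textbf{predicted density}. Let $\sigma_0$ be the logarithm of the density of $\Q_t$ with respect to $\tilde\nu$ on $\cF_0$, and for $x\geq1$ set
\[
\sigma_x=\eta(x)\log\frac{\hat u_{x-1}}{\rho}+(1-\eta(x))\log\frac{1-\hat u_{x-1}}{1-\rho}.
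\]
Then $\Q_t[\sigma_x\,|\,\cF_{x-1}]=S_\rho(\hat u_{x-1})$, and $\textup{Ent}_t(y):=\sum_{x=0}^y\Q_t[\sigma_x]$ is the relative entropy of $\Q_t$ with respect to $\tilde\nu$ on $\cF_y$. It exceeds the relative entropy of $(\eta_t(1),\dots,\eta_t(y))$ with respect to $\nu$ by an amount in $[0,2\log n]$.

A family of \textbf{weights} consists of functions $\psi_x(t,\omega)\in[0,\frac12]$ for $x\in\I{0,N}$, smooth in $t$, such that $\psi_x$ depends on $\omega$ only through $h(x-1)\bmod n^2$. We require that $\psi_0=\dots=\psi_R$ and $\psi_{N-R+1}=\dots=\psi_N$, and that these boundary weights do not depend on $\omega$. Given $\cF_z$, we regard $\ell_z=\sum_{i=1}^R\psi_{z+i}\sigma_{z+i}$ as a function of the pattern on $\I{z+1,z+R}$, and define
\[
\Theta_z=\sum_{\xi,\xi'}p_z(\xi)\rt(\xi,\xi')\big(e^{\ell_z(\xi')-\ell_z(\xi)}-1\big)-\psi_{z+1}p_z[V_z]+p_z\big[(\psi_{z+2}-\psi_{z+1})G_{z+1}\big].
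\]

\begin{lemma}\label{lem:Basic}
Let $\cE_t=\sum_x\psi_x\sigma_x$. For all $0\leq t_1\leq t_2\leq Tn$,
\[
\Q_{t_2}[\cE_{t_2}]-\Q_{t_1}[\cE_{t_1}]\leq o(n)+\int_{t_1}^{t_2}\Q_t\Big[\sum_{x=0}^N\partial_t\psi_x\,\sigma_x+\sum_{z=0}^{N-R}\Theta_z+\psi_0(V_-+G_0)+C\psi_N\Big]dt .
\]
\end{lemma}

\begin{proof}
The exponential of $\cE_{t_2}-\cE_{t_1}-\int_{t_1}^{t_2}(\partial_t\cE+e^{-\cE}\cL_Ne^{\cE})\,dt$, evaluated along the process, has $\P$-mean one. Its $\Q$-mean is therefore at most $e^{o(n)}$. By Jensen's inequality, it remains to bound $\Q_t[\partial_t\cE+e^{-\cE}\cL_Ne^{\cE}]$. We have $\Q_t[\psi_x\partial_t\sigma_x]=0$, since $\psi_x$ is $\cF_{x-1}$-measurable and conditional probabilities sum to one.

Consider a move of $L_z$. It does not change the terms of $\cE$ with $x\leq z$. For $x>z+R$, it leaves $\psi_x$ unchanged, and replaces the conditional law $p$ of $\eta(x)$ by another $\cF_{x-1}$-measurable law $p'$. The corresponding factor $(p'/p)^{\psi_x}$ has conditional mean $\sum p^{1-\psi_x}(p')^{\psi_x}\leq1$ given $\cF_{x-1}$. Integrating out the sites $N,N-1,\dots,z+R+1$ in this order, we see that $\Q_t[e^{-\cE}L_ze^{\cE}]$ is at most the mean of the first sum in $\Theta_z$.

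The same argument applies to $L_-$. If $f$ is the density of $\Q_t$ on $\cF_R$, we are left with
\[
\tilde\nu[f^{1-\psi_0}L_-f^{\psi_0}]\leq\psi_0\tilde\nu[L_-f]=\psi_0\Q_t[V_-].
\]
Here we used concavity, and that $L_-$ preserves $h(R)$, which is independent of $\eta$ under $\tilde\nu$. Conditioning on $\cF_{N-R}$, we similarly bound the contribution of $L_+$ by $\psi_N\Q_t[V_+]$. We conclude with the summation by parts
\[
\sum_{z=0}^{N-R}\psi_{z+1}V_z=\psi_0G_0+\sum_{z=0}^{N-R}(\psi_{z+2}-\psi_{z+1})G_{z+1}-\psi_NG_{N-R+1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:Theta}
\textup{(i)} We always have $\Theta_z\leq C$. If $\psi_{z+1}=\dots=\psi_{z+R}$ identically, then $\Theta_z\leq0$. If the common value is $\frac12$, then $\Theta_z=-\frac12\mathcal D_z$, where
\[
\mathcal D_z=\sum_{\xi,\xi'}\rt(\xi,\xi')\big(\sqrt{p_z(\xi)}-\sqrt{p_z(\xi')}\big)^2 .
\]
\textup{(ii)} Suppose that all weights are at least $\eps>0$, and that for $i\in\I{1,R}$,
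\[
\psi_{z+i}=\psi_{z+1}+\lambda_i+O(\iota^2),\qquad\lambda_i=(i-1)\alpha+\alpha'\sum_{k<i}\eta(z+k),
\]
with $\cF_z$-measurable $\alpha,\alpha'=O(\iota)$. Then, writing $w=\hat u_z$,
\[
\Theta_z\leq\alpha F_\rho(w)+\alpha'\big(wF_\rho(w)-j(w)S_\rho(w)\big)+\iota\,\varpi_\eps\big(\TV{p_z-\nu_w}\big)+C_\eps\iota^2,
\]
where $\varpi_\eps$ is a bounded function with $\varpi_\eps(s)\to0$ as $s\to0$.
\end{lemma}

\begin{proof}
Write $p=p_z$ and $\psi=\psi_{z+1}$. For equal weights, conservation of particles gives
\[
\Theta_z=\sum_{\xi,\xi'}\rt(\xi,\xi')\big(p(\xi)^{1-\psi}p(\xi')^\psi-(1-\psi)p(\xi)-\psi p(\xi')\big)\leq0 .
\]
In general, $p(\xi)e^{\ell_z(\xi')-\ell_z(\xi)}$ is a bounded factor times a product of conditional probabilities, raised to the powers $1-\psi_{z+i}(\xi)$ and $\psi_{z+i}(\xi')$. This proves (i).

In (ii), these powers are at least $\eps$, so the first two derivatives with respect to the weights are bounded by $C_\eps$. We expand around equal weights. The term of order zero is nonpositive, and the term of order one is
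\[
\sum_{\xi,\xi'}\rt(\xi,\xi')p(\xi)^{1-\psi}p(\xi')^\psi\sum_i\big((\lambda_i\sigma_{z+i})(\xi')-(\lambda_i\sigma_{z+i})(\xi)\big)+p[\lambda_2G_{z+1}].
\]
Since $|\sigma_{z+i}(\xi)|\leq C+|\log p(\xi)|$, its coefficients extend continuously to all probability vectors $p$ and all $\psi\in[\eps,\frac12]$. It thus suffices to evaluate it at $p=\nu_w$ for $w\in(0,1)$. There, $\sigma_{z+i}=S_\rho-wS_\rho'+S_\rho'\,\eta(z+i)$, with all functions evaluated at $w$. The sum $\sum_{k<i}\eta(z+k)\eta(z+i)$ is conserved by $L_z$. By the definition of $j$, we obtain
\[
\alpha S_\rho'j-\alpha'(S_\rho-wS_\rho')j+(\alpha+\alpha'w)\nu_w[G_0].
\]
By \eqref{eq:Identities}, this equals $\alpha F_\rho+\alpha'(wF_\rho-jS_\rho)$.
\end{proof}

\subsection{Local equilibrium}

Let $p_z^k$ be the conditional law of the $k$ sites after $z$ given $\cF_z$.

\begin{lemma}\label{lem:Local}
For every $k\geq R$ and every interval $I\subseteq\I{0,N-k}$ of $Y$ sites,
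\[
\frac1{nY}\int_0^{Tn}\sum_{z\in I}\Q_t\Big[\TV{p_z^k-\nu_{\hat u_z}}\Big]dt\leq C_kY^{-1/4}.
\]
\end{lemma}

\begin{proof}
Since $\textup{Ent}_0(N)\leq Cn$, Lemma~\ref{lem:Basic} with all weights equal to $\frac12$ gives $\int_0^{Tn}\sum_z\Q_t[\mathcal D_z]\,dt\leq Cn$. The difference $\Q_t[\hat u_{z+1}\,|\,\cF_z]-\hat u_z$ is the $p_z$-probability that the pattern starts with $01$, minus the probability that it starts with $10$. By (A1), it is at most $C\sqrt{\mathcal D_z}$ in absolute value. Hence
\[
\Q_t[(\hat u_{z+1}-\hat u_z)^2]\leq\Q_t[\hat u_{z+1}^2]-\Q_t[\hat u_z^2]+C\Q_t\big[\sqrt{\mathcal D_z}\big].
\]
By telescoping and Cauchy--Schwarz, the average of the left-hand side over $t$ and $z\in I$ is at most $CY^{-1/2}$. Coupling one site at a time, we have $\TV{p_z^k-\nu_{\hat u_z}}\leq\sum_{i<k}\Q_t[|\hat u_{z+i}-\hat u_z|\,|\,\cF_z]$. The claim follows, as the last $k$ sites of $I$ contribute $O(k/Y)$.
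\end{proof}

\subsection{From flat height functions to exceptional sets}

The next lemma controls the term $\pi(A)$ in Proposition~\ref{pro:Step}. We say that $h$ is \textbf{$\eps$-flat} on a space-time box if $h_t(x)-\rho x+j(\rho)t$ oscillates there by at most $\eps n$.

\begin{lemma}\label{lem:Flat}
Consider a sequence of processes with $N\geq n$ and initial laws at most $e^{Cn}\nu$. Fix $0\leq t_1<t_2$, and let $0\leq x_\ast\leq y$ be sites with $y-x_\ast\leq Cn$ and $R\leq y\leq N-R$. Suppose that for every $\eps>0$ there are events $\mathcal G_n^\eps$, whose complements have exponentially small probability, such that
\begin{itemize}
\item[(i)] on $\mathcal G^\eps_n$, the height is $\eps$-flat on $[t_1n,t_2n]\times\I{x_\ast,y}$;
\item[(ii)] $\P\big(\mathcal G_n^\eps\cap\{(\eta_t(x))_{x\leq x_\ast}\in\cdot\,\}\big)\leq\nu$ for all $t\leq t_2n$.
\end{itemize}
If $A_n$ depends only on $\I{1,y}$ and $\nu(A_n)$ is exponentially small, then so is $\P(\eta_{t_2n}\in A_n)$.
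\end{lemma}

\begin{proof}
Otherwise, along a subsequence and for $\eps_n\to0$ slowly enough, the events $E_n=\mathcal G_n^{\eps_n}\cap\{\eta_{t_2n}\in A_n\}$ define a conditioned sequence. Since $A_n$ is exponentially rare, $\textup{Ent}_{t_2n}(y)\geq cn$. Lemmas~\ref{lem:Basic} and~\ref{lem:Theta}(i) with $\psi_x=\frac12\mathbf 1_{\{x\leq y\}}$ then give
\begin{equation}\label{eq:EntLower}
\textup{Ent}_t(y)\geq cn-C(t_2n-t)-o(n)\qquad\text{for }t\leq t_2n .
\end{equation}
On the other hand, we claim that
\begin{equation}\label{eq:Averages}
\frac1{n^2}\int_{t_1n}^{t_2n}\sum_{x_\ast\leq z<y}\Q_t[g(\hat u_z)]\,dt\longrightarrow0
\end{equation}
for $g(w)=w-\rho$ and for $g(w)=j(w)-j(\rho)$. The first case follows from (i). The second follows from (i), from \eqref{eq:Martingale} for the heights, and from Lemma~\ref{lem:Local} applied to the current. By (A3),
\[
0\leq S_\rho(w)\leq C\big(j(\rho)+j'(\rho)(w-\rho)-j(w)\big),
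\]
so \eqref{eq:Averages} also holds for $g=S_\rho$. By (ii), $\textup{Ent}_t(x_\ast)=o(n)$ uniformly in $t$. Thus the time average of $\textup{Ent}_t(y)$ over $[t_1n,t_2n]$ is $o(n)$, which contradicts \eqref{eq:EntLower}.
\end{proof}

\section{Macroscopic dynamics and boundary conditions}\label{sec:Macro}

We call $H\colon[0,T]\times[0,\Lambda]\to\mathbb R$ a \textbf{macroscopic profile} if there is a conditioned sequence with $N/n\to\Lambda<\infty$ along which $n^{-1}h_{nt}(\lfloor nx\rfloor\wedge N)\to H(t,x)$ uniformly, in $\Q$-probability. The condition on the initial law is now automatic. Bounds on the Poisson clocks show that the rescaled heights are tight along every conditioned sequence, with Lipschitz limits. We can intersect $E_n$ with slowly shrinking balls around a point in the support of a limit law. Hence \emph{every sequence of events of probability $e^{-o(n)}$ has a subsequence of subevents which defines a macroscopic profile.}

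We use the following classical facts, which hold under (A3) in the open rectangle.
\begin{itemize}
\item[(F1)] If a Lipschitz function $H$ is a viscosity solution of $\partial_tH+j(\partial_xH)=0$, then $u=\partial_xH$ is a Kruzhkov entropy solution of $\partial_tu+\partial_xj(u)=0$; see \cite{KR}. If $H$ is differentiable at a point, with $\partial_xH=w$, then $H$ has constant time derivative $wj'(w)-j(w)$ along the backward line of velocity $j'(w)$ from this point to the boundary; see \cite{CS}.
\item[(F2)] A bounded entropy solution has strong $L^1$ traces at $t=0$, at $x=0$ and at $x=\Lambda$; see \cite{Vas}. We denote the last two by $u_-(t)$ and $u_+(t)$.
\item[(F3)] Two entropy solutions satisfy $\partial_t(u-U)_++\partial_x\Phi(u,U)\leq0$ in the sense of distributions, where $\Phi(u,U)=\mathbf 1_{\{u>U\}}(j(u)-j(U))$; see \cite{Kru}.
\end{itemize}

\begin{proposition}\label{pro:Macro}
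In the low density phase, there is $a\in[\rs,\bar\rho)$ such that every macroscopic profile is a viscosity solution, and $u=\partial_xH$ satisfies for almost all $t$
\begin{equation}\label{eq:BC}
u_-(t)\in\{\rho\}\cup[\bar\rho,1],\qquad u_+(t)\leq a .
\end{equation}
In the two cases of Theorem~\ref{thm:Mixing}, we can take the value of $a$ given there, and then also $j(u_+)\leq j(a)$.
\end{proposition}

The condition on $u_-$ is the boundary condition of Bardos, le Roux and N\'ed\'elec \cite{BLN}.

\subsection{The equation in the bulk}

\begin{lemma}\label{lem:Bulk}
For arbitrary reservoirs, every macroscopic profile is a viscosity solution of $\partial_tH+j(\partial_xH)=0$. Moreover, the predicted density at time $nt$ and site $\lfloor nx\rfloor$ converges to $u(t,x)$ in measure with respect to $dt\,dx\,d\Q$.
\end{lemma}

\begin{proof}
Along a subsequence, the laws of the predicted densities converge to a Young measure on $[0,1]$. We write $\langle\cdot\rangle$ for the average over its variable $w$ at the point $(t,x)$. By Lemma~\ref{lem:Local} and \eqref{eq:Martingale},
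\begin{equation}\label{eq:Young}
\partial_xH=\langle w\rangle,\qquad\partial_tH=-\langle j(w)\rangle .
\end{equation}
Jensen's inequality gives $\partial_tH+j(\partial_xH)\geq0$ almost everywhere. By concavity, this passes to mollifications of $H$, so $H$ is a viscosity supersolution.

Let $\Psi(t,x,h)\in[0,\frac14]$ be smooth with compact support in $(0,T)\times(0,\Lambda)\times\mathbb R$. We use the weights
\[
\psi_x=\eps+\Psi\big(t/n,(x-1)/n,h(x-1)/n\big),
\]
with heights represented in $(-n^2/2,n^2/2]$. Lemma~\ref{lem:Theta}(ii) applies with $\iota=1/n$, $\alpha=\partial_x\Psi/n$ and $\alpha'=\partial_h\Psi/n$. In Lemma~\ref{lem:Basic} on $[0,Tn]$, the left-hand side is at least $-C\eps n$, and the reservoirs contribute at most $C\eps n$. We divide by $n$, let $n\to\infty$ using Lemma~\ref{lem:Local}, and then let $\eps\to0$. This gives
\begin{equation}\label{eq:WeightedLimit}
\iint\Big\langle\partial_t\Psi\,S(w)+\partial_x\Psi\,F(w)+\partial_h\Psi\,\big(wF(w)-j(w)S(w)\big)\Big\rangle\,dx\,dt\geq0
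\end{equation}
for $(S,F)=(S_\rho,F_\rho)$, with the derivatives evaluated at $(t,x,H(t,x))$. Put $\tilde\Psi=\Psi(t,x,H(t,x))$. For the pairs $(1,0)$, $(0,1)$ and $(w,j(w))$, the integrand equals $\partial_t\tilde\Psi$, $\partial_x\tilde\Psi$ and $\partial_t\tilde\Psi\,\partial_xH-\partial_x\tilde\Psi\,\partial_tH$ by \eqref{eq:Young}. All three integrate to zero. So \eqref{eq:WeightedLimit} also holds for
\[
S=S_r+\kappa,\qquad F=F_r+\kappa j'(r),\qquad r\in(0,1),\ \kappa>0 .
\]
As $S_r'$ increases and $j'$ decreases, Chebyshev's integral inequality gives $(w-r)F_r(w)\leq(j(w)-j(r))S_r(w)$. Together with $S_r(w)\geq2(w-r)^2$, this yields a constant $C_1$, independent of $r$ and $\kappa$, with
\begin{equation}\label{eq:Chebyshev}
(w-r)F(w)-(j(w)-j(r))S(w)\leq C_1\kappa S_r(w).
\end{equation}

Suppose now that $H$ is not a subsolution. Then there is a smooth $\phi$ such that $H-\phi$ has a strict local maximum, equal to zero, at a point where $\partial_t\phi+j(\partial_x\phi)=2\delta>0$. The slope $r_0=\partial_x\phi$ at this point lies in $[0,1]$. Let $\theta$ be smooth, with $\theta=0$ on $(-\infty,0]$ and $\theta'>0$ on $(0,\infty)$. We take $\Psi=\theta(h-\phi+\eps')$, multiplied by a fixed cutoff which is constant near the touching point. For small $\eps'$, the integrand of \eqref{eq:WeightedLimit} is supported in an arbitrarily small neighborhood of that point, and equals a positive multiple of
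\[
\theta'\,\big\langle(w-\partial_x\phi)F(w)-(j(w)+\partial_t\phi)S(w)\big\rangle .
\]
Let $\kappa=\delta/C_1$. If $r$ is close to $r_0$, then $\partial_t\phi+j(r)\geq\delta$ in this neighborhood, and by \eqref{eq:Chebyshev} the bracket is at most $-\delta\kappa+|\partial_x\phi-r|\sup|F|$. Since $\sup|F|\leq C|\log(r(1-r))|$, we can choose first $r$ and then $\eps'$ to make this negative. This contradicts \eqref{eq:WeightedLimit}.

Hence $H$ is a viscosity solution, and in particular solves the equation almost everywhere. By \eqref{eq:Young}, $\langle j(w)\rangle=j(\langle w\rangle)$, so the Young measure is the Dirac mass at $u$.
\end{proof}

\subsection{Entropy flux at the reservoirs}

Let $\varphi\colon(0,T)\to[0,\frac14]$ be smooth, compactly supported and not identically zero. We will use two consequences of \eqref{eq:Martingale}. First, if $R\leq x_n\leq N-R$ and $x_n/n\to x\in[0,\Lambda]$, then
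\begin{equation}\label{eq:Current}
\int\varphi(t)\Q_{nt}[J_{x_n}]\,dt\longrightarrow\int\varphi'(t)H(t,x)\,dt .
\end{equation}
The limit equals $\int\varphi\,j(u_-)$ for $x=0$ and $\int\varphi\,j(u_+)$ for $x=\Lambda$. Second, consider the average of the laws of $\eta_{nt}$ under $\Q$ with density proportional to $\varphi(t)$, seen from one end of the segment. Each of its limit points is stationary for the corresponding half-line process.

\begin{lemma}\label{lem:Traces}
Every macroscopic profile satisfies the following for almost all $t$.
\begin{itemize}
\item[(i)] If $L_-$ is Bernoulli of density $\rho$, then $F_\rho(u_-)\leq0$.
\item[(ii)] If $L_+$ is Bernoulli of density $r$, then $F_r(u_+)\geq0$.
\item[(iii)] For arbitrary $L_+$, we have $u_+\leq\rho_+$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\zeta$ be smooth and nonincreasing, equal to one near $0$ and to zero on $[\delta,\infty)$. For (i), take $\psi_x=\eps+\varphi(t/n)\zeta(x/n)$. The term $V_-+G_0$ vanishes by Lemma~\ref{lem:Algebra}. Passing to the limit as for \eqref{eq:WeightedLimit} gives $\iint(\varphi'\zeta S_\rho(u)+\varphi\zeta'F_\rho(u))\geq0$. As $\delta\to0$, we get $\int\varphi F_\rho(u_-)\leq0$. Claim (ii) is the mirror image of (i).

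For (iii), we cut off the weights at a microscopic distance $Y$ from the exit:
\[
\psi_x=\eps+\varphi(t/n)\,\zeta\big((N-x)/n\big)\min\big(1,(N-R-x)_+/Y\big).
\]
Consider the law of $\hat u_z$ at time $nt$, where $z$ is uniform in $\I{N-R-Y,N-R}$ and $t$ has density proportional to $\varphi$. Let $\gamma$ be a limit point as first $n\to\infty$ and then $Y\to\infty$. By Lemma~\ref{lem:Local} and the stationarity noted above, $\gamma$ is a far-field law.

On the ramp, Lemma~\ref{lem:Theta}(ii) applies with $\iota=1/Y$, $\alpha=-\varphi/Y$ and $\alpha'=0$. The $O(R)$ windows at its two corners contribute at most $C_\eps/Y$ by the same Taylor expansion. We take the limits $n\to\infty$, $Y\to\infty$, $\eps\to0$ and $\delta\to0$ in Lemma~\ref{lem:Basic}, in this order. Together with \eqref{eq:Current} and Lemma~\ref{lem:Local}, we obtain
\[
\int\varphi\,F_\rho(u_+)\,dt\geq\int\varphi\,dt\int F_\rho\,d\gamma,\qquad\int\varphi\,j(u_+)\,dt=\int\varphi\,dt\int j\,d\gamma .
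\]
By the second relation, we may replace $F_\rho$ by $F_{\rs}$ in the first. The function $F_{\rs}$ is strictly decreasing on $[0,1]$, and $\gamma$ is supported in $[0,\rho_+]$. Hence $\int\varphi\,(F_{\rs}(u_+)-F_{\rs}(\rho_+))\geq0$ for all $\varphi$, which proves (iii).
\end{proof}

For $\rho<\rs$, the function $F_\rho$ is positive on $[0,\rs]\setminus\{\rho\}$. Thus Lemma~\ref{lem:Traces}(i) gives
\begin{equation}\label{eq:Alternative}
u_-(t)=\rho\quad\text{or}\quad u_-(t)>\rs .
\end{equation}

\subsection{The capacity of a Bernoulli reservoir}

It remains to exclude $u_-\in(\rs,\bar\rho)$.

\begin{lemma}\label{lem:Capacity}
Let $L_-$ be Bernoulli of density $\rho<\rs$. Then every stationary law $\pi$ of the left half-line process has current $\pi[J_R]\leq j(\rho)$. Consequently, $j(u_-)\leq j(\rho)$ for every macroscopic profile.
\end{lemma}

\begin{proof}
The second claim follows from the first and \eqref{eq:Current}. If the first claim fails, it fails for an extremal stationary law $\pi$, with current $j_1>j(\rho)$. Call a configuration \emph{typical} if $-h_t(0)/t\to j_1$ almost surely for the process started there. By the ergodic theorem, $\pi$-almost every configuration is typical. Choose
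\[
\rs<a_1<a_2<\bar\rho\quad\text{and}\quad j_2\qquad\text{with}\qquad j(\rho)<j_2<j(a_2)<j(a_1)<j_1 .
\]
By finite speed, $(h_t(0))_{t\leq Tn}$ can be computed on a segment of length $\lceil\Lambda n\rceil$ for large $\Lambda$, up to an exponentially small probability. So we may use macroscopic profiles on the half-line.

\emph{Step 1: typical configurations satisfy $h_0(x)<a_1x$ for all large $x$.} Otherwise, the scales $n$ with $h_0(n)\geq a_1n$ give a profile with $H(0,1)\geq a_1$ and $H(t,0)=-j_1t$. By concavity, $\partial_tH+j'(a_1)\partial_xH\geq a_1j'(a_1)-j(a_1)$. Integrating from $(0,1)$ to $(t,0)$, where $t=1/|j'(a_1)|$, gives $H(t,0)\geq-j(a_1)t$. This contradicts $j(a_1)<j_1$.

\emph{Step 2: for all large $\ell$, some typical configuration is empty on $\I{1,\ell}$ and satisfies $h_0(x)\leq a_2x$ for all $x$.} For large $\ell$, a set of positive $\pi$-measure satisfies $h_0(x)\leq a_1x$ for all $x\geq\ell$. In such a configuration, we can empty $\I{1,\ell}$ by finitely many jumps to the right within some $\I{1,M}$, and these jumps only lower the height. By (A1), with positive probability, these are the only clock rings during $[0,1]$ that involve $\I{1,M}$. Independently and with positive probability, the remaining clocks ring at most $(a_2-a_1)x/R$ times at each site $x>M$. The configuration at time $1$ then has both properties. By stationarity, such configurations have positive $\pi$-measure, so one of them is typical.

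\emph{Step 3: the jam does not return.} Start from this configuration, let $v_0=\max|j'|$, and set
\[
\tau=\inf\{t\geq\ell/v_0:h_t(0)\leq-j_2t\}.
\]
As $j_2<j_1$, the time $\tau$ is almost surely finite. Hence there is an integer $n\geq\ell/v_0$ such that $E_n=\{n-1<\tau\leq n\}$ has probability at least $n^{-2}$. Letting $\ell\to\infty$ along a subsequence, with $\ell/n\to\lambda\in[0,v_0]$, we obtain a profile on $[0,1]\times[0,\Lambda]$, where $\Lambda>v_0+1$. It satisfies $H(0,x)\leq a_2x$ for all $x$, as well as $H(0,x)=0$ for $x\leq\lambda$, and
\begin{equation}\label{eq:Stopped}
H(t,0)\geq-j_2t\ \text{ for }\lambda/v_0<t<1,\qquad H(1,0)\leq-j_2 .
\end{equation}

By (F2), for almost every $t$ there are points of differentiability $(t,x_k)$ with $x_k\to0$ and $u(t,x_k)\to w:=u_-(t)$. Suppose that $w>\rs$. The backward characteristics from these points move to the right and reach time zero. By (F1),
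\[
H(t,0)=H(0,t|j'(w)|)+t\big(wj'(w)-j(w)\big).
\]
If $t>\lambda/v_0$, concavity gives $H(t,0)\leq-t\big(j(w)+(a_2-w)j'(w)\big)\leq-tj(a_2)$, contrary to \eqref{eq:Stopped}. If $t<\lambda/v_0$, the first term vanishes, and $H(t,0)<-t\big(j(w)+(\rs-w)j'(w)\big)\leq-tj(\rs)$. This is impossible since $\partial_tH\geq-j(\rs)$. So \eqref{eq:Alternative} gives $u_-=\rho$ almost everywhere. Then $H(1,0)=-j(\rho)>-j_2$, contrary to \eqref{eq:Stopped}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:Macro}]
The equation holds by Lemma~\ref{lem:Bulk}. The condition on $u_-$ follows from \eqref{eq:Alternative} and Lemma~\ref{lem:Capacity}. Under (LD1), we take $a=\rho_+$ by Lemma~\ref{lem:Traces}(iii). If $a=\rs$, the bound $j(u_+)\leq j(a)$ is trivial.

Under (LD2), we use Lemma~\ref{lem:Traces}(ii) and that $F_r$ is strictly decreasing on $[\max(r,\rs),1]$. For $r\geq\rs$, this gives $a=r$, and $j(u_+)\leq j(r)$ is the mirror image of Lemma~\ref{lem:Capacity}. For $\rho\leq r<\rs$, integration by parts gives $F_r(\bar r)=-\int_r^{\bar r}S_r''\,(j-j(r))<0$. Hence we can take $a<\bar r\leq\bar\rho$.
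\end{proof}

\subsection{Relaxation in finite time}

With $a$ from Proposition~\ref{pro:Macro}, set
\[
\varsigma=\frac{j(a)-j(\rho)}{a-\rho}\in(0,j'(\rho)),\qquad t_\ast=\frac{\bar\rho-\rho}{j(a)-j(\rho)},\qquad T_0=\frac{2}{j(a)-j(\rho)}+\frac2{j'(\rho)} .
\]

\begin{corollary}\label{cor:Relax}
In the low density phase, every macroscopic profile satisfies the following.
\begin{itemize}
\item[(i)] We have $u=\rho$ in the wedge $\{x<\Lambda-\varsigma(t_\ast\Lambda-t)\}$.
\item[(ii)] If $u(0,x)=\rho$ for $x<\Lambda-2$, then $u=\rho$ for all $t\geq T_0$.
\item[(iii)] If $\Lambda=1$, $u(0,\cdot)=1$ and $j(u_+)\leq j(a)$, then $\int_0^1u(t,x)\,dx>\rho$ for all $t<t_\ast$.
\end{itemize}
\end{corollary}

\begin{proof}
We have $\Phi(\rho,u)\geq j'(\rho)(\rho-u)_+$ and $\Phi(\rho,u_-)=0$. So (F3) shows that $u\geq\rho$ for $x<x_0+j'(\rho)t$, whenever $x_0\geq0$ and $u(0,\cdot)\geq\rho$ on $(0,x_0)$.

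For upper bounds, let $U$ be an entropy solution with $U_-\in\{\rho\}\cup[\bar\rho,1]$ and $U_+\in\{\rho,a\}$. By \eqref{eq:BC}, $\Phi(u_-,U_-)\leq0\leq\Phi(u_+,U_+)$. Hence $u\leq U$ at time zero implies $u\leq U$ at all times. Set
\[
K(t,x)=\min_{w\in[a,1]}\big(w(x-\Lambda)-j(w)t\big),\qquad U^m=\partial_x\max\big(K,\ \rho(x-\Lambda)-j(\rho)t-m\big).
\]
Here, $\partial_xK$ is the rarefaction fan from $1$ to $a$ centered at $\Lambda$, and $U^m$ joins the constant $\rho$ to this fan by an entropic shock. Its trace at $\Lambda$ is $a$ before time $m/(j(a)-j(\rho))$, and $\rho$ afterwards. Taking $w=a$ and $w=\bar\rho$ in the minimum shows that
\begin{equation}\label{eq:Um}
U^m=\rho\quad\text{if}\quad x<\Lambda-\frac m{a-\rho}+\varsigma t\quad\text{or}\quad x<\Lambda-\frac{m}{\bar\rho-\rho}.
\end{equation}

For (i), let $m=(\bar\rho-\rho)\Lambda$ and $t_0=\Lambda/|j'(\bar\rho)|$. The shock is at $x=0$ at time $t_0$, and at a positive position afterwards. Let $U=\partial_xK$ before $t_0$ and $U=U^m$ after $t_0$. Then $U(0,\cdot)=1$, while $U_-\geq\bar\rho$ before $t_0$ and $U_-=\rho$ after $t_0$. Thus $u\leq U$. By concavity, $t_\ast-1/\varsigma\geq1/|j'(\bar\rho)|$, so the wedge is contained in $\{t>t_0+x/j'(\rho)\}$. Now (i) follows from \eqref{eq:Um} and the lower bound with $x_0=0$.

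In (iii), we also have $\Phi(U_-,u_-)\leq0\leq\Phi(U_+,u_+)$ for $t<t_\ast$. So $u=U$ at these times, and the shock has not yet reached $x=1$.

For (ii), let $m=2(1-\rho)$, so that the shock starts at $\Lambda-2$. If $\Lambda>m/(\bar\rho-\rho)$, then $U^m_-=\rho$ by \eqref{eq:Um}. Hence $u\leq U^m$, and the claim follows with the lower bound. Otherwise $t_\ast\Lambda\leq T_0$, and (i) applies.
\end{proof}

\section{Approximation in the low density phase}\label{sec:Proofs}

We now combine the previous sections. The next proposition says that the boundary layer at the exit is halved in a time proportional to its width, however long the segment is.

\begin{proposition}\label{pro:Halve}
In the low density phase, there exist $T,C,c>0$ such that for all integers $1\leq n<N$ and all laws $\pi$,
\[
\dist(\pi P_{Tn},N-n)\leq\dist(\pi,N-2n)+Ce^{-cn}.
\]
\end{proposition}

\subsection{From relaxation to approximation by a product measure}

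\begin{proof}[Proof of Proposition~\ref{pro:Halve}]
There is a law at distance $\dist(\pi,N-2n)$ from $\pi$ whose marginal on $\I{1,N-2n}$ is $\nu$. We may therefore assume that $\dist(\pi,N-2n)=0$, which implies $\pi\leq e^{Cn}\nu$. It suffices to show that $\dist(\pi P_{Tn},N-n)$ is exponentially small along every sequence of such laws with $n\to\infty$ and $N/n\to\Lambda\in[1,\infty]$.

Let $v=j'(\rho)/2$, $T_1=T_0+1$ and $s=1/(2C_0)$. Fix an integer $k$ with $kvs\geq2+C_0T_1$, and set $T=T_1+ks$. For $i\in\I{0,k}$, let
\[
t_i=T_1+is,\qquad x_i=N-n-(k-i)vsn .
\]
We couple our process with the stationary left half-line process of law $\nu$, so that they agree initially on $\I{1,N-2n}$. By finite speed, $\dist(\pi P_{t_0n},x_0)$ is exponentially small. Whenever $x_{i+1}\geq1$, Proposition~\ref{pro:Step} gives
\[
\dist(\pi P_{t_{i+1}n},x_{i+1})\leq\dist(\pi P_{t_in},x_i)+\P(\eta_{t_in}\in A_i)+Ce^{-cn},
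\]
where $\nu(A_i)$ is exponentially small and $A_i$ depends only on the sites up to $\lceil x_{i+1}+n/2\rceil\leq N-R$. Since $k$ is fixed, it remains to verify the assumptions of Lemma~\ref{lem:Flat} on the time interval $[T_0n,t_in]$.

Let $x_\ast=\lfloor N-Bn\rfloor_+$ with $B=2+C_0T+kvs$. Up to an exponentially small probability, the coupled processes agree on $\I{1,x_\ast}$ until time $Tn$. This gives assumption (ii). For (i), we show that $h$ is $\eps$-flat on $[T_0n,Tn]\times\I{x_\ast,N}$, up to an exponentially small probability.

Suppose first that $\Lambda<\infty$. If the claim fails, we find a macroscopic profile for which $H-\rho x+j(\rho)t$ is not constant on $\{t\geq T_0\}$. By Hoeffding's inequality, $u(0,x)=\rho$ for $x<\Lambda-2$, so this contradicts Corollary~\ref{cor:Relax}(ii). If $\Lambda=\infty$, consider the open gas on the last $\lceil(B+C_0T+1)n\rceil$ sites, with $L_-$ attached at their left end and the same initial configuration. By finite speed, the two height functions differ by a constant on the box, up to an exponentially small probability. This reduces the claim to the first case.
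\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $\bar\dist_t(x)=\sup_\pi\dist(\pi P_t,x)$, which is nonincreasing in $t$. For $1\leq b\leq D\leq N$, let $k$ be minimal with $2^kb\geq D$. We apply Proposition~\ref{pro:Halve} successively with $n=2^{k-1}b,\dots,2b,b$. The total time is at most $2TD$, and the errors sum to at most $Ce^{-cb}$. Hence
\begin{equation}\label{eq:Dyadic}
\bar\dist_{t+2TD}(N-b)\leq\bar\dist_t(N-D)+Ce^{-cb}\qquad\text{for all }t\geq0 .
\end{equation}
For $D=N$, the first term on the right vanishes. Since $\mu P_t=\mu$, this gives \eqref{eq:Main}.
\end{proof}

\subsection{From approximation to mixing times}

\begin{lemma}\label{lem:Reset}
For every $b$, there is $p_b>0$ such that for all $N\geq b+R$, $t\geq0$, $k\in\mathbb N$ and all laws $\pi$,
\[
\TV{\pi P_{t+k}-\mu}\leq2\bar\dist_t(N-b)+(1-p_b)^k .
\]
\end{lemma}

\begin{proof}
By (A1), we can split off from $\cL_N$ a small multiple of the TASEP generator with an exit at $N$, and give its bonds and its exit their own clocks. Call a unit time interval a \emph{reset} if, among all clocks involving the last $b$ sites, only the TASEP clocks within these sites ring, and they do so in $b$ sweeps from left to right, each ending with the exit. This has a probability $p_b>0$ which does not depend on $N$. A reset empties the last $b$ sites, while the other sites evolve without reference to them.

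The event that $[t+i,t+i+1]$ is the last reset in $[t,t+k]$ is independent of $\eta_{t+i}$. On this event, $\eta_{t+k}$ is a function of the later clocks and of the restriction of $\eta_{t+i}$ to $\I{1,N-b}$. For the initial laws $\pi$ and $\mu$, the laws of this restriction differ by at most $2\bar\dist_t(N-b)$. Summing over $i$, we conclude.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Mixing}]
Lemma~\ref{lem:Reset} and \eqref{eq:Dyadic} with $D=N$ give $\tmix(\eps)\leq2TN+C_\eps$. By finite speed, the process started from the full configuration still has a full middle third at time $cN$, with probability tending to one. By Theorem~\ref{thm:Main}, this event has vanishing $\mu$-probability. So $\tmix(\eps)$ is of order $N$.

For the upper bound in \eqref{eq:Cutoff}, let $n=N$, fix $\delta\in(0,1)$, and set $s=\delta/(2C_0+4\varsigma)$. Starting from time $t_\ast N$ and site $(1-\delta)N$, we apply Proposition~\ref{pro:Step} backwards with $v=\varsigma$, in time steps $sN$, until the site is smaller than $1$. The number of steps is bounded. Consider a step from $((t+s)N,xN)$ back to time $tN$. The box $[t-s,t]\times[0,x+C_0s]$ lies strictly inside the wedge of Corollary~\ref{cor:Relax}(i), and in particular $t>s$. Hence, for every sequence of initial laws, $h$ is $\eps$-flat on the rescaled box up to an exponentially small probability. Lemma~\ref{lem:Flat} with $x_\ast=0$ then controls the exceptional set of this step. We conclude that $\bar\dist_{t_\ast N}((1-\delta)N)\to0$. By \eqref{eq:Dyadic} with $D=\lceil\delta N\rceil$ and Lemma~\ref{lem:Reset},
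\[
\limsup_{N\to\infty}\tmix(\eps)/N\leq t_\ast+2T\delta ,
\]
and we let $\delta\to0$.

For the lower bound, start from the full configuration and fix $t<t_\ast$. By Proposition~\ref{pro:Macro}, Corollary~\ref{cor:Relax}(iii) applies to every resulting macroscopic profile. By compactness, there is $\delta>0$ such that $\eta_{tN}$ contains at least $(\rho+\delta)N$ particles with probability tending to one. By Theorem~\ref{thm:Main}, this event has vanishing $\mu$-probability. Thus $\tmix(\eps)\geq tN$ for all large $N$.
\end{proof}

\end{document}
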